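\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[british]{babel}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{assumption*}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Flip}{\mathbf F(S,\gamma)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Subexponential rates for Markov processes with momentum]{Hidden reversibility and the subexponential convergence rate of Markov processes with momentum}
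\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Markov processes that are reversible up to a flip of the momentum and damp the momentum at a positive rate. We prove that every such process is self-adjoint at long times: its semigroup is the direct sum of an exponentially decaying part and a part that is self-adjoint for an equivalent inner product, with universal constants. This yields a variational formula for the subexponential rate of convergence in total variation, with upper and lower bounds at all times and without Lyapunov functions. It also yields the Kipnis--Varadhan central limit theorem for these processes.

We apply the theory to the comparison of sampling algorithms. On every smooth log-Lipschitz target without a Poincar\'e inequality, kinetic Langevin dynamics, randomised Hamiltonian Monte Carlo, the refreshed Bouncy Particle and Zig-Zag samplers and local Metropolis algorithms all converge at the rate of the overdamped Langevin diffusion. For the four kinetic samplers, the lower bound needs no growth condition on the derivatives of the potential. In contrast, the Zig-Zag process without refreshment doubles the polynomial exponent on Student targets in every dimension.
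\end{abstract}

\maketitle

\section{Introduction}

Subexponential rates of convergence of Markov processes are usually obtained from Lyapunov functions. Drift conditions give upper bounds~\cite{MT,DFG}. Bre\v{s}ar and Mijatovi\'c~\cite{BM}, developing ideas of Hairer~\cite{H}, found companion conditions that give lower bounds at all times. The two bounds agree only for a well chosen Lyapunov function, and finding one typically requires precise radial asymptotics of the coefficients.

The difficulty is greatest for processes with momentum. For the damped Hamiltonian system in~\cite[Sec.~3.3]{BM}, the lower drift condition does not detect the polynomial behaviour. The rate is found there by a separate argument, in dimension one and up to a factor $t^{\pm\eps}$. Yet these are the processes for which the closing question of~\cite{BM} matters most: which of two sampling algorithms converges faster on a given target? Momentum is added to samplers in order to accelerate them, and it can double the polynomial exponent~\cite{VR,GRW}.

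In this paper we identify the rate for a general class of processes with momentum. Let $Z$ have invariant measure $\mu$. Suppose that reversing time has the same effect as flipping the momentum, and that the momentum is damped at a positive rate. We show that the rate of convergence of $Z$ is
\[
r(t)=\sup_{s\geq1}\beta(s)e^{-t/s},\quad\text{where}\quad
\beta(s)=\sup_{0\leq f\leq1}\Big\{\Var_\mu(f)-\frac s2\,\E_\mu\big[(f(Z_1)-f(Z_0))^2\big]\Big\}.
\]
Thus every test function gives a lower bound, and the best such bound is the true rate. This holds up to constant factors for regular polynomial rates, and on the logarithmic scale in general. Statements of this kind are familiar for reversible processes, where the spectral theorem is available. Our main structural result is that the spectral theorem is available here as well, although the generator may be hypoelliptic and far from normal.

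Since $\beta$ involves only the displacement over one unit of time, it is easily compared across processes. We deduce that friction or refreshment at a fixed positive rate, however small, removes any gain from momentum in the order of convergence. We then show that the Zig-Zag process without refreshment keeps the full gain on Student targets in all dimensions. For the Cauchy target this confirms a conjecture of Gao, Roberts and Wang~\cite{GRW}.

Section~\ref{sec:main} states the general theorems and Section~\ref{sec:examples} their applications. Section~\ref{sec:splitting} proves the splitting of the semigroup. Section~\ref{sec:proofs} derives the remaining results of Section~\ref{sec:main} from it, and Section~\ref{sec:examples_proofs} proves those of Section~\ref{sec:examples}. Section~\ref{sec:conclusion} lists open questions.

\section{Main results}\label{sec:main}

\subsection{Basic definitions}
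Let $Z=(Z_t)_{t\geq0}$ be a c\`adl\`ag Markov process on a Polish space $\cZ$, with transition kernels $P_t$ and invariant probability measure $\mu$. We write $\ip\cdot\cdot$ and $\|\cdot\|$ for the inner product and norm of the real space $L^2(\mu)$. On this space $P_t=e^{-tA}$ is a strongly continuous contraction semigroup, whose generator $-A$ has domain $\cD(A)$. We measure convergence by the non-increasing functions
\[
d_\nu(t):=\|\nu P_t-\mu\|_{\TV}=\sup_{|g|\leq1}|\nu P_tg-\mu(g)|,\qquad
N(t):=\sup_{0\leq f\leq1}\Var_\mu(P_tf),
\]
and write $d_z$ if $\nu=\delta_z$. In Sections~\ref{sec:main} and~\ref{sec:proofs} we assume that $Z$ is \emph{ergodic}, i.e.\ $d_z(t)\to0$ for $\mu$-almost every $z$. A set $D$ is \emph{small} if $P_{t_0}(z,\cdot)\geq\eta$ for all $z\in D$, for some $t_0>0$ and some non-zero measure $\eta$. The letters $c,C$ denote positive constants that may change between occurrences, and $a\asymp b$ means $cb\leq a\leq Cb$.

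\subsection{Reversibility at long times}
Our results hold under the following \emph{flip condition}.

\begin{assumption*}[$\Flip$]
Let $S:\cZ\to\cZ$ be a measurable involution preserving $\mu$, write $Sf:=f\circ S$, and let $\gamma>0$. Assume that\\
\textbf{(i)} $P_t^*=SP_tS$ on $L^2(\mu)$ for all $t\geq0$;\\
\textbf{(ii)} $\ip{Af}f\geq\frac\gamma4\|f-Sf\|^2$ for all $f\in\cD(A)$.
\end{assumption*}

In kinetic models $S(x,v)=(x,-v)$. Condition (i) is then detailed balance up to the flip, and (ii) holds with $\gamma$ equal to the friction or the refreshment rate. A reversible process satisfies $\mathbf F(\mathrm{id},\gamma)$ for every $\gamma$. By (i), each $P_t$ is symmetric for the symmetric, but in general indefinite, form
\[
[f,g]:=\ip f{Sg}.
\]

\begin{thm}[Hidden reversibility]\label{thm:split}
Let $\Flip$ hold and set $\kappa:=\gamma/4$. Then $L^2(\mu)=\cM\oplus\cN$ for closed $P_t$-invariant subspaces satisfying $[\cM,\cN]=0$ and the following.
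\begin{enumerate}
\item[(a)] We have $\frac12\|f\|^2\leq[f,f]\leq\|f\|^2$ on $\cM$. Moreover, $\cM\subset\cD(A)$, and $A$ is self-adjoint on the Hilbert space $(\cM,[\cdot,\cdot])$ with spectrum in $[0,\kappa]$.
\item[(b)] We have $\|P_tf\|\leq2e^{-\kappa t}\|f\|$ for all $f\in\cN$ and $t\geq0$.
\item[(c)] The projection onto $\cM$ along $\cN$ has norm at most $2$.
\end{enumerate}
\end{thm}

The spectra of the two parts need not be separated, and the proof uses neither ergodicity nor any smoothing property.

\subsection{The rate of convergence and ergodic averages}
Define
\begin{gather}
\cQ(f):=\ip f{f-P_1f}=\tfrac12\E_\mu\big[(f(Z_1)-f(Z_0))^2\big],\nonumber\\
\beta(s):=\sup_{0\leq f\leq1}\{\Var_\mu(f)-s\cQ(f)\},\qquad r(t):=\sup_{s\geq1}\beta(s)e^{-t/s}.\label{eq:profile}
\end{gather}
We are interested in the subexponential case, where $\beta(s)>0$ for all $s$. We call $\beta$ \emph{doubling} if in addition $\sup_{s\geq1}\beta(s)/\beta(2s)<\infty$. An initial law is \emph{local} if it has a bounded density with respect to $\mu$ that vanishes outside an $S$-invariant small set.

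\begin{thm}[Rate of convergence]\label{thm:rate}
Let $\Flip$ hold, let $\beta(s)>0$ for all $s$, and let $\nu$ be local.
\begin{enumerate}
\item[(a)] For every $\eps\in(0,1)$ there exist $c,C\in(0,\infty)$ such that
\[
c\,r(Ct)\leq d_\nu(t)\leq C\,r(ct)^{1-\eps}\qquad\text{for all }t\geq1.
\]
The same bounds hold for $N(t)$.
\item[(b)] If $\beta$ is doubling, then $N(t)\asymp d_\nu(t)\asymp\beta(t)$ for $t\geq1$. Moreover, $d_z(t)\asymp\beta(t)$ for $\mu$-almost every $z$, with constants depending on $z$.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:log}
The function $-\log r$ is positive, non-decreasing and concave. Hence (a) gives $\log d_\nu(t)\asymp\log r(t)$ in absolute value for large $t$, with no regularity assumption on $\beta$. It also shows that $\log d_\nu(t)/\log t$ and $\log r(t)/\log t$ have the same upper limit and the same lower limit.
\end{rem}

The next result extends the theorem of Kipnis and Varadhan~\cite{KV} from reversible processes to our setting. Set $I_t(f):=\int_0^tf(Z_u)\ud u$.

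\begin{thm}[Ergodic averages]\label{thm:clt}
Let $\Flip$ hold and let $f\in L^2(\mu)$ have mean zero. Then $\sup_{t\geq1}t^{-1}\E_\mu[I_t(f)^2]<\infty$ if and only if, for some $C<\infty$,
\begin{equation}\label{eq:dual}
|\ip fh|\leq C\cQ(h)^{1/2}\qquad\text{for all }h\in L^2(\mu).
\end{equation}
In this case, for the stationary process, $t^{-1/2}I_t(f)$ converges in law to a centred (possibly degenerate) normal distribution.
\end{thm}

\subsection{Applying the theorems in practice}
It suffices to know $\cQ$ in a coarse sense. Let $\cQ_1,\cQ_2$ be non-negative quadratic forms on subspaces of $L^2(\mu)$, and define $\beta_i,r_i$ as in~\eqref{eq:profile}, with $f$ ranging over the domain of $\cQ_i$. Write $\cQ_1\preceq\cQ_2$ if there is $L\geq1$ with the following property. For each $f$ in the domain of $\cQ_2$ there is $u$ in the domain of $\cQ_1$, with values in $[0,1]$ whenever $f$ has values in $[0,1]$, such that
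\[
\|f-u\|^2+\cQ_1(u)\leq L\cQ_2(f).
\]

\begin{lem}\label{lem:compare}
Let $\cQ_1\preceq\cQ_2$. Then $\beta_2(2Ls)\leq2\beta_1(s)$ for $s\geq1$. If $\beta_1(1)>0$, then $r_2(2Lt)\leq Cr_1(t)$. A function satisfying~\eqref{eq:dual} for $\cQ_1$ also satisfies it for $\cQ_2$.
\end{lem}

\begin{proof}
For $0\leq f\leq 1$ we have $\Var_\mu(f)\leq2\|f-u\|^2+2s\cQ_1(u)+2\beta_1(s)$, which proves the first claim. The second follows, since the values $s<2L$ contribute at most $e^{-t}\leq r_1(t)/\beta_1(1)$ to $r_2(2Lt)$. For the third, use $|\ip gf|\leq|\ip gu|+\|g\|\|f-u\|$.
\end{proof}

\subsection{Sketch of the proofs}
Condition (ii) says that $\|P_tf\|$ can decay slowly only if $P_tf$ is nearly even under $S$. On nearly even functions $[\cdot,\cdot]$ is positive, so (i) acts like true reversibility. This gives a three-lines inequality for $t\mapsto\|P_tf\|$ (Lemma~\ref{lem:three}). We take $\cN$ to be the space of rapidly decaying functions and use that inequality to run the semigroup backwards on the complement of $\cN$. The resulting group is self-adjoint.

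The spectral theorem then identifies $N$. Finally, a renewal argument shows that a single local initial law already sees the worst-case rate $N$. That step relies on the log-convexity of correlations, which is again supplied by Theorem~\ref{thm:split}.

\subsection{Related literature}

\paragraph{\textbf{Lyapunov functions and lower bounds.}}
The closest work in aim is~\cite{H,BM}, and its discrete-time sequel~\cite{BMR}, which treats sampling algorithms on heavy-tailed targets. These methods need no reversibility of any kind and cover $f$-variation, so they are not contained in ours. Our gain is that the two bounds match for every process in the class, whatever the geometry of $\mu$.

\paragraph{\textbf{Weak Poincar\'e inequalities and hypocoercivity.}}
The function $\beta$ is the optimal one in the weak Poincar\'e inequality of R\"ockner and Wang~\cite{RW}, who relate it in both directions to the $L^2$ decay of normal semigroups. See~\cite{ALPW} for Markov chains and~\cite{CGGR} for examples. Subexponential upper bounds for kinetic processes are proved in~\cite{GW,ADW,BSWW}. In Section~\ref{subsec:universality_proof} we use the test function $v\cdot\nabla\phi$ of Dolbeault, Mouhot and Schmeiser~\cite{DMS}. Lemma~\ref{lem:local} is in the spirit of the space-time Poincar\'e inequalities of~\cite{AAMN,DHHM}.

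\paragraph{\textbf{Indefinite inner products.}}
H\'erau, Hitrik and Sj\"ostrand~\cite{HHS} used the form $[\cdot,\cdot]$ to prove that the exponentially small eigenvalues of Kramers--Fokker--Planck operators are real at low temperature. The abstract background to Theorem~\ref{thm:split} is the local spectral theory of Langer, Markus and Matsaev~\cite{LMM}. We give a direct proof with explicit constants. The martingale approximation in the proof of Theorem~\ref{thm:clt} is that of~\cite{KV}; for earlier non-reversible extensions see~\cite{KLO}.

\paragraph{\textbf{Non-reversible Monte Carlo.}}
Condition (i) is the symmetry studied in~\cite{AL}. Adding momentum gives at most a quadratic speed-up, see~\cite{EL} for exponential rates and~\cite{GRW} for subexponential ones. For the unrefreshed Zig-Zag process, the polynomial exponent in total variation was found in dimension one in~\cite{VR}.

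\section{Applications to kinetic Langevin dynamics, piecewise deterministic samplers and Metropolis algorithms}\label{sec:examples}

Let $U\in C^\infty(\R^n)$ be bounded below, with $\pi(\ud x)=e^{-U(x)}\ud x$ a probability measure. Put $\bar\pi(\ell):=\pi(|x|>\ell)$ and $\cE(h):=\int|\nabla h|^2\ud\pi$ for $h\in H^1(\pi)$. Let $\beta_\pi$ and $r_\pi$ be given by~\eqref{eq:profile} with $\cE$ in place of $\cQ$. They depend on the target alone, and $\beta_\pi$ is strictly positive if and only if $\pi$ satisfies no Poincar\'e inequality.

\subsection{A universal rate}
We consider two families of samplers.

\smallskip\noindent\textbf{Assumption A$_{\mathrm K}$.}
\emph{The process $Z=(X,V)$ is, for some $\gamma>0$, kinetic Langevin dynamics, randomised Hamiltonian Monte Carlo, the Bouncy Particle sampler or the Zig-Zag process. Its generator is, respectively,}
\begin{align}
&v\cdot\nabla_x-\nabla U\cdot\nabla_v+\gamma(\Delta_v-v\cdot\nabla_v),\tag{KL}\\
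&v\cdot\nabla_x-\nabla U\cdot\nabla_v+\gamma(\Pi-I),\tag{RHMC}\\
&v\cdot\nabla_x+(v\cdot\nabla U)_+(\mathcal B-I)+\gamma(\Pi-I),\tag{BPS}\\
&v\cdot\nabla_x+\textstyle\sum_{i=1}^n\big((v_i\partial_iU)_++\gamma/2\big)(F_i-I).\tag{ZZ}
\end{align}
Here $\mu=\pi\otimes\varpi$, where $\varpi$ is uniform on $\{\pm1\}^n$ for (ZZ) and standard Gaussian otherwise. The operator $\Pi$ averages over $v$, $\mathcal B$ reflects $v$ in the hyperplane orthogonal to $\nabla U(x)$, and $F_i$ changes the sign of $v_i$.

\smallskip\noindent\textbf{Assumption A$_{\mathrm R}$.}
\emph{Either $Z$ is the overdamped Langevin diffusion, with generator $-\bar A:=\Delta-\nabla U\cdot\nabla$, or the following holds. The gradient $\nabla U$ is bounded, and $Z$ jumps at rate one according to a $\pi$-reversible kernel $\mathsf K$ such that, for some $c,\delta>0$ and all $a>0$,}
\[
\mathsf K(x,\ud y)\geq c\,\mathbf 1\{|y-x|\leq\delta\}\ud y\quad\text{for all }x,\qquad\sup_x\int e^{a|y-x|}\mathsf K(x,\ud y)<\infty.
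\]
This covers random walk Metropolis with Gaussian proposals and the Metropolis-adjusted Langevin algorithm. If $\nabla^2U$ is also bounded, it covers Hamiltonian Monte Carlo with any step size and any fixed number of leapfrog steps.

\begin{thm}\label{thm:universal}
Suppose that $\pi$ satisfies no Poincar\'e inequality, and let \emph{A$_{\mathrm K}$} or \emph{A$_{\mathrm R}$} hold. Let $\nu$ have compact support and a bounded density with respect to $\mu$.
\begin{enumerate}
\item[(a)] There exist $c,C\in(0,\infty)$ such that $d_\nu(t)\geq c\,r_\pi(Ct)$ for all $t\geq1$.
\end{enumerate}
Under \emph{A$_{\mathrm K}$}, assume from now on that $\nabla U$ is bounded. For \emph{(KL)} and \emph{(RHMC)}, one may assume instead that $\nabla^2U$ is bounded below.
\begin{enumerate}
\item[(b)] For every $\eps\in(0,1)$ there exist $c,C\in(0,\infty)$ such that $d_\nu(t)\leq C\,r_\pi(ct)^{1-\eps}$ for all $t\geq1$.
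\item[(c)] If $\beta_\pi$ is doubling, then $N(t)\asymp d_\nu(t)\asymp d_z(t)\asymp\beta_\pi(t)$ for $t\geq1$ and $\mu$-almost every $z$. For the kinetic and overdamped Langevin diffusions this holds for every $z$.
\item[(d)] A centred $g\in L^2(\pi)$ has $\sup_{t\geq1}t^{-1}\E_\mu[I_t(g)^2]<\infty$ if and only if $|\int gh\,\ud\pi|\leq C\cE(h)^{1/2}$ for all $h\in H^1(\pi)$. In this case the central limit theorem holds for $g$.
\end{enumerate}
\end{thm}

By Remark~\ref{rem:log}, all these algorithms have the same polynomial or stretched exponential exponent on every log-Lipschitz target. By (a), and (b) for the overdamped diffusion, no kinetic sampler in A$_{\mathrm K}$ has a better exponent than that diffusion, however fast the derivatives of $U$ grow.

\begin{exam}\label{ex:profiles}
\emph{Polynomial tails.} If $x\cdot\nabla U(x)\to n+\alpha$ as $|x|\to\infty$, with $\alpha>0$, then $\beta_\pi(t)\asymp\bar\pi(\sqrt t)$, which is doubling. For Student targets with $\alpha$ degrees of freedom, the common rate is thus $t^{-\alpha/2}$. After rescaling, the case $n=1$ of (KL) is the system of~\cite[Sec.~3.3]{BM}. For smooth potentials, part (c) removes the factors $t^{\pm\eps}$ from the total variation bounds given there.

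\emph{Stretched exponential tails.} If $x\cdot\nabla U(x)\asymp|x|^p$ for large $|x|$, with $p\in(0,1)$, then $-\log r_\pi(t)\asymp t^{p/(2-p)}$.

\emph{No radial asymptotics.} If $\pi$ is comparable to an invertible linear image of a product of one-dimensional Student laws with $\alpha_1,\dots,\alpha_n$ degrees of freedom, then $\beta_\pi(t)\asymp t^{-\min_i\alpha_i/2}$.
\end{exam}

\subsection{The Zig-Zag process without refreshment}\mbox{}

\smallskip\noindent\textbf{Assumption A$_{\mathrm Z}$.}
\emph{The process $Z$ is \emph{(ZZ)} with $\gamma=0$, and $U(x)=\psi(x^\intercal\Sigma x)$. Here $\Sigma$ is symmetric and positive definite, $\psi\in C^\infty([0,\infty))$, $\psi'>0$, and $2y\psi'(y)\to n+\alpha$ as $y\to\infty$ for some $\alpha>0$.}

\begin{thm}\label{thm:zigzag}
Let \emph{A$_{\mathrm Z}$} hold, and let $\nu$ have compact support and a bounded density with respect to $\mu$. Then $N(t)\asymp d_\nu(t)\asymp\bar\pi(t)$ for $t\geq1$.
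\end{thm}

\begin{rem}[\textbf{doubling of the exponent}]
On multivariate Student targets, the Zig-Zag rate is $t^{-\alpha}$ if $\gamma=0$ and $t^{-\alpha/2}$ for every $\gamma>0$. No process of bounded speed, started in a compact set, can improve on $t^{-\alpha}$. For the Cauchy law on $\R$ we obtain $N(t)\asymp t^{-1}$, against $t^{-1/2}$ for the overdamped diffusion. These are the $L^2$ rates conjectured in~\cite{GRW} on numerical evidence. The theorem also shows that condition (ii) cannot be dropped from Theorem~\ref{thm:rate}.
\end{rem}

\section{Splitting of semigroups under the flip condition}\label{sec:splitting}

Let $\Flip$ hold and recall $\kappa=\gamma/4$. Since $\|f-Sf\|^2=2\|f\|^2-2[f,f]$ and $[P_tf,P_tf]=[P_{2t}f,f]$, for $f\in\cD(A)$ we have
\[
\tfrac{\ud}{\ud t}\|P_tf\|^2\leq-\gamma\|P_tf\|^2+\gamma[P_{2t}f,f].
\]
Integrating, and using the density of $\cD(A)$, we obtain
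\begin{equation}\label{eq:basic}
\|P_tf\|^2\leq e^{-\gamma t}\|f\|^2+\int_0^t\gamma e^{-\gamma(t-u)}[P_{2u}f,f]\,\ud u\qquad\text{for all }f\in L^2(\mu).
\end{equation}

\begin{lem}[Three-lines inequality]\label{lem:three}
For all $f\in L^2(\mu)$ and $T>0$,
\[
\sup_{0\leq t\leq T}e^{\kappa t}\|P_tf\|\leq2\max\{\|f\|,e^{\kappa T}\|P_Tf\|\}.
\]
If $\sup_{t\geq0}e^{\kappa t}\|P_tf\|$ is finite, then it is at most $2\|f\|$.
\end{lem}

\begin{proof}
Let $a$ be the supremum and $b\leq a$ the maximum. For $u\leq T$ we have $|[P_{2u}f,f]|\leq abe^{-2\kappa u}$. This is clear if $2u\leq T$, and otherwise follows from $[P_{2u}f,f]=[P_{2u-T}f,P_Tf]$. By~\eqref{eq:basic}, for $t\leq T$,
\[
\|P_tf\|^2\leq ab\big(e^{-\gamma t}+2(e^{-2\kappa t}-e^{-\gamma t})\big)\leq2abe^{-2\kappa t}.
\]
Hence $a^2\leq2ab$. For the second claim, repeat the argument with $T=\infty$ and $b=\|f\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
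Let $\cN$ be the invariant subspace of all $f$ with $\sup_te^{\kappa t}\|P_tf\|<\infty$. By Lemma~\ref{lem:three} it satisfies (b), and is therefore closed. Let $\cM:=\{f:[f,\cN]=0\}=(S\cN)^\perp$, which is closed and invariant as well.

\smallskip\noindent\underline{Step 1: backward orbits.}
Fix $f\in\cM$ and put $g_T:=(I+e^{2\kappa T}P_T^*P_T)^{-1}Sf$. Then $\|g_T\|\leq\|f\|$ and
\begin{equation}\label{eq:gT}
\|g_T\|^2+e^{2\kappa T}\|P_Tg_T\|^2=[g_T,f]\leq\|f\|^2.
\end{equation}
Lemma~\ref{lem:three} gives $\|P_tg_T\|\leq2e^{-\kappa t}\|f\|$ for $t\leq T$. Thus every weak limit point of $g_T$, as $T\to\infty$, lies in $\cN$. It follows that $[g_T,f]\to0$, so both terms on the left of~\eqref{eq:gT} tend to zero.

Put $h_T:=e^{2\kappa T}SP_Tg_T$. By (i) we have $f=Sg_T+P_Th_T$. Hence $P_Th_T\to f$ and $e^{-\kappa T}\|h_T\|\to0$. Applying Lemma~\ref{lem:three} to $h_T$ gives
\[
\|P_{T-t}h_T\|\leq2e^{\kappa t}(\|f\|+o(1))\qquad\text{for }t\leq T.
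\]
Along a subsequence, $P_{T-t}h_T$ converges weakly to some $f^{(t)}$ for every integer $t\geq0$, and hence for every real $t\geq0$. For $g\in\cN$ we have $[P_{T-t}h_T,g]=[h_T,P_{T-t}g]\to0$. Therefore
\[
f^{(0)}=f,\qquad f^{(t)}\in\cM,\qquad P_uf^{(t+u)}=f^{(t)},\qquad\|f^{(t)}\|\leq2e^{\kappa t}\|f\|.
\]

\noindent\underline{Step 2: positivity.}
Apply~\eqref{eq:basic} to $f^{(t)}$ and let $t\to\infty$. Since $[f^{(u)},f^{(u)}]=[f^{(2u)},f]$ and $2\kappa<\gamma$, we get
\begin{equation}\label{eq:positive}
\|f\|^2\leq\int_0^\infty\gamma e^{-\gamma u}[f^{(2u)},f]\,\ud u.
\end{equation}
If $P_tf=0$, then $[f^{(2u)},f]=[f^{(2u+t)},P_tf]=0$ for all $u$, and so $f=0$. Hence $P_t$ is a bijection of $\cM$. The semigroup thus extends to a strongly continuous group of $[\cdot,\cdot]$-symmetric operators on $\cM$, with $\|P_{-t}\|\leq2e^{\kappa t}$ for $t\geq0$.

The operator $B:=\int_0^\infty\gamma e^{-\gamma u}P_{-2u}\ud u$ is bounded on $\cM$ and commutes with the group. By~\eqref{eq:positive}, $(f,g):=[Bf,g]$ is an equivalent inner product with $(f,f)\geq\|f\|^2$, and every $P_t$ is symmetric for it. So $A|_\cM$ is self-adjoint for $(\cdot,\cdot)$, and the growth bounds as $t\to\pm\infty$ place its spectrum in $[0,\kappa]$. In particular it is bounded, and $B=\gamma(\gamma-2A)^{-1}$. Consequently
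\[
[f,f]=\big((I-2A/\gamma)f,f\big)\geq\tfrac12(f,f)\geq\tfrac12\|f\|^2.
\]
As $A$ is $[\cdot,\cdot]$-symmetric, (a) follows.

\smallskip\noindent\underline{Step 3: the direct sum.}
Let $f\in L^2(\mu)$. By the Riesz theorem in $(\cM,[\cdot,\cdot])$, there is a unique $f_0\in\cM$ with $[f-f_0,\cM]=0$. This condition says that $S(f-f_0)\in\cM^\perp=S\cN$, i.e.\ $f-f_0\in\cN$. Finally, $\frac12\|f_0\|^2\leq[f_0,f_0]=[f_0,f]$ gives (c).
\end{proof}

From now on we write $f=f_0+f_1$ with $f_0\in\cM$ and $f_1\in\cN$. Let $\sigma_f$ be the spectral measure of $f_0$ on $[0,\kappa]$. Then
\begin{equation}\label{eq:cm}
[P_tf,f]=\int e^{-\lambda t}\sigma_f(\ud\lambda)+O(e^{-\kappa t}\|f\|^2).
\end{equation}
Set $q(f):=\int\lambda\,\sigma_f(\ud\lambda)+\|f_1\|^2$.

\begin{lem}\label{lem:form}
For $f\in\cM$ we have $\|Af\|^2\leq\gamma q(f)/2$ and $q(f)/4\leq\ip{Af}f\leq4q(f)$. On all of $L^2(\mu)$ we have $\cQ\asymp q$, with constants depending only on $\gamma$.
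\end{lem}

\begin{proof}
Let $f\in\cM$, so that $q(f)=[Af,f]$. Then $\|Af\|^2\leq2[Af,Af]\leq2\kappa q(f)$. With (ii), this gives
\[
|\ip{Af}f-q(f)|=|\ip{Af}{f-Sf}|\leq\big(2q(f)\ip{Af}f\big)^{1/2},
\]
which implies the second claim. For any $f\in L^2(\mu)$,
\begin{equation}\label{eq:Qidentity}
2\cQ(f)=\big(\|f\|^2-\|P_1f\|^2\big)+\|f-P_1f\|^2.
\end{equation}
On $\cM$, the first term equals $2\int_0^1\ip{AP_uf}{P_uf}\ud u\asymp q(f)$, and the second is at most $\|Af\|^2$. Thus $\cQ\asymp q$ on $\cM$. On $\cN$, the operator $I-P_1$ has the bounded inverse $\sum_{k\geq0}P_k$. So for general $f$, \eqref{eq:Qidentity} gives $\|f_1\|^2\leq C\|f-P_1f\|^2\leq C\cQ(f)$. Since $\cQ^{1/2}$ is a seminorm and $\cQ(f_1)\leq2\|f_1\|^2$, the triangle inequality completes the proof.
\end{proof}

\section{Two-sided bounds on the ergodicity of Markov processes}\label{sec:proofs}

Throughout this section $\Flip$ holds, and $\bar f:=f-\mu(f)$.

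\subsection{The rate in \texorpdfstring{$L^2$}{L2}}

\begin{prop}\label{prop:L2}
There exist $c,C,s_0\in(0,\infty)$, depending only on $\gamma$, such that for all $t,u\geq0$,
\begin{align}
N(t)&\geq\tfrac1{16}\beta(s)e^{-Ct/s}&&\text{for }s\geq s_0,\label{eq:Nlower}\\
N(t+u)&\leq C\beta(s)+Ce^{-cu/s}N(t)&&\text{for }s\geq1.\label{eq:Nupper}
\end{align}
\end{prop}

\begin{proof}
Let $0\leq f\leq1$ and $g:=\bar f$. Choose $C_0$ with $q\leq C_0\cQ$. For $s\geq s_0:=2C_0$, put $\lambda:=4C_0/s\leq2$. Then
\[
\|g\|^2\leq4[g_0,g_0]+2\|g_1\|^2\leq4\sigma_g([0,\lambda])+4q(g)/\lambda\leq4\sigma_g([0,\lambda])+s\cQ(f).
\]
Moreover, $e^{-2\lambda t}\sigma_g([0,\lambda])\leq[P_tg_0,P_tg_0]\leq4\|P_tg\|^2\leq4N(t)$. This proves~\eqref{eq:Nlower}.

Next let $y(t):=\int e^{-2\lambda t}\sigma_g(\ud\lambda)+\|P_tg_1\|^2$, which is comparable to $\Var_\mu(P_tf)$. With $\tau:=\kappa^{-1}\log4$, Theorem~\ref{thm:split} and Lemma~\ref{lem:form} give $y(t)-y(t+\tau)\geq cq(P_tg)\geq c\cQ(P_tf)$. Since $0\leq P_tf\leq1$, the definition of $\beta$ yields
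\[
y(t)\leq C_1\beta(s)+C_1s\big(y(t)-y(t+\tau)\big)
\]
for some $C_1\geq1$. Equivalently, $y(t+\tau)-C_1\beta(s)\leq(1-1/(C_1s))(y(t)-C_1\beta(s))$. Iteration gives~\eqref{eq:Nupper}.
\end{proof}

We also use the following observation. Suppose that $b$ is positive and non-increasing, with $b(t)\leq Db(2t)$ for $t\geq1$, and that
\begin{equation}\label{eq:iterate}
N(2t)\leq Cb(t)+N(t)/(2D)\qquad\text{for all large }t.
\end{equation}
Then $N(2t)/b(2t)\leq CD+\frac12N(t)/b(t)$, and hence $N\leq C'b$ on $[1,\infty)$.

\subsection{Small sets and local initial laws}
Let $\nu=\rho\mu$ with $\rho$ bounded. By (i) alone, $\nu P_{2t}g-\mu(g)=[P_t\bar g,P_tS\bar\rho]$, and therefore
\begin{equation}\label{eq:dupper}
d_\nu(2t)\leq2\|\rho\|_\infty N(t).
\end{equation}
The next proposition is a converse. Its proof uses Nummelin's splitting~\cite{Nu}, with a regeneration measure chosen so that~\eqref{eq:cm} applies to the renewal sequence.

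\begin{prop}\label{prop:renewal}
If $\nu$ is local, then $N(4t)\leq Cd_\nu(t)+Ce^{-ct}$ for all $t\geq0$.
\end{prop}

\begin{proof}
\underline{Step 1: regeneration.}
Let $\rho$ vanish outside $D=SD$, where $P_{t_0}(z,\cdot)\geq\eta$ for $z\in D$. Invariance gives $\mu\geq\mu(D)\eta$, so $\eta=\phi\mu$ with $\phi$ bounded. For bounded $f\geq0$, condition (i) gives
\[
\eta P_{u+t_0}f=\ip{P_{t_0}P_uS\phi}{Sf}\geq\eta(P_uS\phi)\,\mu(f\mathbf 1_D).
\]
By ergodicity, $\eta(P_uS\phi)>0$ for some $u$. Put $T:=2t_0+u$ and $K:=P_T$. For a small $\theta>0$ and $\chi:=\theta S\rho$, the kernel $R:=K-\chi\otimes\nu$ is then non-negative. It satisfies $R1=1-\chi$ and $\mu R=\mu-\theta\nu$. Define
\[
G_k:=\mu R^k1,\qquad g_k:=G_k-G_{k+1}=\theta\nu R^k1,\qquad e_k:=\nu K^kS\rho-1=[K^kS\bar\rho,S\bar\rho].
\]
Apply the identity $K^k=R^k+\sum_{j<k}K^j(\chi\otimes\nu)R^{k-1-j}$ to the function $1$ and integrate against $\nu$. This gives $1=g_k/\theta+\sum_{j<k}(1+e_j)g_{k-1-j}$, that is,
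\begin{equation}\label{eq:renewal}
G_k=g_k/\theta+\sum_{j<k}e_jg_{k-1-j}.
\end{equation}

\noindent\underline{Step 2: a bound on $G$.}
Let $b_j:=C\big(\int e^{-\lambda jT}\sigma_{S\bar\rho}(\ud\lambda)+e^{-\kappa jT}\big)$. By~\eqref{eq:cm}, we may choose $C$ so that $b_0\geq1/\theta$ and $b_{j+1}\geq|e_j|$ for all $j$. Since $|e_j|\leq\|\rho\|_\infty d_\nu(jT)$, we also have
\[
b_j\leq Cd_\nu(jT)+Ce^{-\kappa jT}.
\]
So $(b_j)$ decreases strictly to zero, and it is log-convex. As $b_j\to0$, there is $\delta_0>0$ such that
\[
\delta\sum_{j\geq0}b_0^{3/4}b_j^{1/4}e^{-\delta j/2}\leq\tfrac12\qquad\text{for all }\delta\in(0,\delta_0].
\]
Fix $m\geq1$ and take $\delta:=\min\{\delta_0,(2m)^{-1}\log(b_0/b_m)\}$. Log-convexity gives $b_j\leq b_0e^{-2\delta j}$ for $j\leq m$. Hence $\sum_{j\leq m}e^{\delta j}b_j\leq1/(2\delta)$.

Let $W:=\sum_{k\leq2m}e^{\delta k}G_k$ and $E:=\sum_{k\leq2m}e^{\delta k}$. Summation by parts gives $\sum_{k\leq2m}e^{\delta k}g_k\leq1+\delta W$. By~\eqref{eq:renewal} and $\sum_kg_k\leq1$, we have $G_k\leq b_m+\sum_{j\leq m\wedge k}b_jg_{k-j}$. Therefore
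\[
W\leq b_mE+(1+\delta W)/(2\delta),\qquad\text{so that}\qquad W\leq2b_mE+1/\delta.
\]
Since $W\geq G_{2m}E$ and $E\geq(e^{2\delta m}-1)/\delta$, we conclude that
\begin{equation}\label{eq:G}
G_{2m}\leq2b_m+1/(e^{2\delta m}-1)\leq Cd_\nu(mT)+Ce^{-cm}.
\end{equation}

\noindent\underline{Step 3: conclusion.}
For $l\leq k$, decomposing at the first regeneration gives
\begin{equation}\label{eq:first}
K^k=R^lK^{k-l}+\sum_{j<l}R^j\chi\otimes\nu K^{k-1-j},\qquad R^l1+\sum_{j<l}R^j\chi=1.
\end{equation}
Take $k=3m$ and $l=2m$. For $0\leq f\leq1$ we get $|K^{3m}\bar f|^2\leq|K^{3m}\bar f|\leq R^{2m}1+d_\nu(mT)$. Hence $N(3mT)\leq G_{2m}+d_\nu(mT)$. For $t\geq3T$, choose $m=\lceil t/T\rceil$ and use~\eqref{eq:G}. Smaller $t$ are covered by enlarging $C$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
\underline{Part (a)}. Inequality~\eqref{eq:Nlower} gives $N(t)\geq cr(Ct)$, because the values $s<s_0$ contribute at most $e^{-t/s_0}$ to $r(t)$ and $\beta(s_0)>0$. As $\beta$ is positive, both $N$ and $r$ decay more slowly than any exponential.

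For the upper bound, let $c$ be as in~\eqref{eq:Nupper}, and put $\Lambda:=-\log r(\eps cu)$ and $s:=cu/\Lambda$. Then $s\geq1$ for large $u$, and $\beta(s)\leq r(\eps cu)e^{\eps cu/s}=e^{-(1-\eps)\Lambda}$. So~\eqref{eq:Nupper} with $t=0$ gives $N(u)\leq Cr(\eps cu)^{1-\eps}$.

The exponential term in Proposition~\ref{prop:renewal} is at most $N(4t)/2$ for large $t$. Together with~\eqref{eq:dupper} and the monotonicity of $d_\nu$, this gives
\begin{equation}\label{eq:dN}
cN(4t)\leq d_\nu(t)\leq CN(t/2)\qquad\text{for all }t\geq0,
\end{equation}
and (a) follows.

\smallskip\noindent\underline{Part (b)}. Taking $s=t$ in~\eqref{eq:Nlower} gives $N\geq c\beta$. Taking $u=t$ and $s=t/J$ in~\eqref{eq:Nupper}, with $J$ a large constant, gives~\eqref{eq:iterate} with $b=\beta$. Thus $N\asymp\beta$, and $d_\nu\asymp\beta$ by~\eqref{eq:dN}.

We turn to starting points. By Theorem~\ref{thm:split}, $\|(P_u-I)P_{t/3}\|\leq C(1+u)/t$ for $t\geq1$ and $u\geq0$. Since $\nu P_{t+u}g-\nu P_tg=[(P_u-I)P_{2t/3}\bar g,P_{t/3}S\bar\rho]$, we obtain
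\begin{equation}\label{eq:shift}
\|\nu P_{t+u}-\nu P_t\|_{\TV}\leq C(1+u)N(t/3)/t\leq C(1+u)\beta(t)/t.
\end{equation}
Now~\eqref{eq:first}, with $k=2m$ and $l=m$, gives
\[
\|\delta_zK^{2m}-\nu K^{2m}\|_{\TV}\leq2R^m1(z)+C\frac{\beta(m)}m\sum_{j<m}(j+1)R^j\chi(z).
\]
The last sum is at most $\sum_{j\geq0}R^j1(z)$, whose $\nu$-integral is at most $1/\theta$. Since $(g_k)$ is non-increasing, \eqref{eq:G} gives $\nu R^m1\leq CG_{\lfloor m/2\rfloor}/m\leq C\beta(m)/m$. By monotonicity in time,
\begin{equation}\label{eq:points}
\int\|\delta_zP_t-\nu P_t\|_{\TV}\,\nu(\ud z)\leq C\beta(t)/t\qquad\text{for }t\geq1.
\end{equation}
Divide by $\beta(t)$ and sum over $t=2^k$. For $\nu$-almost every $z$, this shows that $d_z(2^k)=d_\nu(2^k)+o(\beta(2^k))$, and hence $d_z\asymp\beta$.

By ergodicity, $P_1$ is irreducible and aperiodic on an absorbing set of full measure. Such a set is an increasing union of small sets $D_k$, see~\cite[Prop.~5.5.5 and Thm~5.5.7]{MT}. Applying the above to $\nu=\mu(\,\cdot\mid D_k\cap SD_k)$ for all large $k$ completes the proof.
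\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
We show that both conditions are equivalent to
\begin{equation}\label{eq:Hminus}
\int\lambda^{-1}\sigma_f(\ud\lambda)<\infty.
\end{equation}
By (i), $\ip{Sh}{P_uSh}=\ip h{P_uh}$ for all $h$. In particular $\cQ(Sh)=\cQ(h)$. So, by Lemma~\ref{lem:form}, condition~\eqref{eq:dual} says that $|[f_0,h_0]+[f_1,h_1]|\leq Cq(h)^{1/2}$ for all $h$. By the spectral theorem this is~\eqref{eq:Hminus}.

The same identity gives $\E_\mu[I_t(Sf)^2]=\E_\mu[I_t(f)^2]$. By Cauchy--Schwarz and~\eqref{eq:cm},
\begin{align*}
\E_\mu[I_t(f)^2]\geq\E_\mu[I_t(f)I_t(Sf)]&=\int_0^t(t-u)\big([P_uf,f]+[P_uSf,Sf]\big)\ud u\\
&\geq\int\!\!\int_0^t(t-u)e^{-\lambda u}\,\ud u\,\sigma_f(\ud\lambda)-Ct.
\end{align*}
By monotone convergence, the variance bound therefore implies~\eqref{eq:Hminus}.

Conversely, assume~\eqref{eq:Hminus}. For $g\in\cD(A)$, the martingale $M^g_t:=g(Z_t)-g(Z_0)+I_t(Ag)$ has stationary increments and variance $2t\ip{Ag}g$. Put $h_\delta:=(\delta+A)^{-1}f_0$ and $g_\delta:=h_\delta+\int_0^\infty P_uf_1\,\ud u$, so that $f=Ag_\delta+\delta h_\delta$. Dominated convergence gives $\delta\|h_\delta\|^2\to0$ as $\delta\to0$. With Lemma~\ref{lem:form}, it also gives
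\[
\ip{A(g_\delta-g_{\delta'})}{g_\delta-g_{\delta'}}\leq4\int\lambda\Big(\frac1{\delta+\lambda}-\frac1{\delta'+\lambda}\Big)^2\sigma_f(\ud\lambda)\to0\qquad\text{as }\delta,\delta'\to0.
\]
So there is a square-integrable martingale $M$ with stationary ergodic increments such that $\sup_tt^{-1}\E_\mu[(M^{g_\delta}_t-M_t)^2]\to0$. Choosing $\delta=1/t$ gives $\E_\mu[(I_t(f)-M_t)^2]=o(t)$. The variance bound follows, and the martingale central limit theorem gives the last claim.
\end{proof}

\section{Proofs of the examples in Section~\ref{sec:examples}}\label{sec:examples_proofs}

\subsection{The flip condition}\label{subsec:flip_proof}
Under A$_{\mathrm K}$ and A$_{\mathrm R}$, compact sets are small and $Z$ is irreducible and aperiodic, hence ergodic. These standard facts use only local properties of $U$. They follow from hypoellipticity and controllability for the diffusions~\cite{MSH}, from paths with finitely many refreshments and no other jumps for the piecewise deterministic samplers~\cite{BS,DBD,BRZ}, and from the assumed minorisation for $\mathsf K$.

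Under A$_{\mathrm R}$, condition $\mathbf F(\mathrm{id},1)$ holds. Under A$_{\mathrm K}$, let $S(x,v):=(x,-v)$. We claim that (i) holds and that
\begin{equation}\label{eq:micro}
\ip{Af}f\geq\gamma\|f-\Pi f\|^2\qquad\text{for }f\in\cD(A).
\end{equation}
This implies (ii), because $f-Sf=(I-S)(f-\Pi f)$.

For (KL), the space $C_c^\infty$ is a core for every smooth $U$, see~\cite[Prop.~5.5]{HN}. Both claims then follow from integration by parts and the Gaussian Poincar\'e inequality.

For the other samplers, first set $\gamma=0$. The Hamiltonian flow satisfies (i). For (BPS) and (ZZ), the jump rates $\lambda_i$ and velocity reflections $R_i$ satisfy
\[
\lambda_i(x,-R_iv)=\lambda_i(x,v),\qquad\textstyle\sum_i\big(\lambda_i(x,v)-\lambda_i(x,-v)\big)=v\cdot\nabla U(x).
\]
So the weight $e^{-U(x_0)}\exp(-\int_0^t\sum_i\lambda_i(x_u,v_u)\ud u)\prod_k\lambda_{i_k}(x_{t_k},v_{t_k-})$ of a path is unchanged by reversing time and velocity. For fixed jump times and types, the motion preserves $\ud x\otimes\varpi$. This proves (i), and the invariance of $\mu$, which gives $\ip{Af}f\geq0$. Restoring $\gamma$ adds to $A$ a bounded symmetric operator that commutes with $S$ and dominates $\gamma(I-\Pi)$. The claim follows.

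\subsection{The universal rate}\label{subsec:universality_proof}
We regard functions of $x$ as elements of $L^2(\mu)$.

\begin{prop}\label{prop:forms}
Under \emph{A$_{\mathrm K}$} or \emph{A$_{\mathrm R}$} we have $\cQ\preceq\cE$. Under the additional assumption in Theorem~\ref{thm:universal}, we also have $\cE\preceq\cQ$.
\end{prop}

\begin{proof}
\underline{Kinetic samplers}. For $h\in C_c^\infty(\R^n)$ we have $h(X_1)-h(X_0)=\int_0^1V_u\cdot\nabla h(X_u)\ud u$. Jensen's inequality and stationarity give $\cQ(h)\leq\cE(h)/2$. This extends to $H^1(\pi)$ by density, so $\cQ\preceq\cE$.

For the converse, let $\phi\in C_c^\infty(\R^n)$ and $|\phi|_*^2:=\|\bar A\phi\|^2+\cE(\phi)$. We first check that $\|\nabla^2\phi\|\leq C|\phi|_*$. If $\nabla^2U$ is bounded below, this follows from Bochner's identity $\|\bar A\phi\|^2=\|\nabla^2\phi\|^2+\int\nabla\phi^\intercal\nabla^2U\nabla\phi\,\ud\pi$. If $\nabla U$ is bounded, two integrations by parts give $\|\nabla^2\phi\|^2\leq\|\Delta\phi\|^2+C\|\nabla\phi\|\|\nabla^2\phi\|$, and $\|\Delta\phi\|\leq C|\phi|_*$.

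By Dynkin's formula, $\phi$ and $w:=v\cdot\nabla\phi$ lie in $\cD(A)$, and $A\phi=-w$. For (KL) and (RHMC),
\[
Aw=\Delta\phi-v^\intercal\nabla^2\phi\,v+\bar A\phi+\gamma w.
\]
For (BPS) and (ZZ), $|Aw|\leq C(1+|v|^2)(|\nabla^2\phi|+|\nabla\phi|)$. Since $Sw=-w$, in all cases $\|A^*w\|=\|Aw\|\leq C|\phi|_*$. Testing against $h\in C_c^\infty(\R^n)$ gives $\ip h{A^*w}=-\int\nabla h\cdot\nabla\phi\,\ud\pi$, so $\Pi A^*w=-\bar A\phi$. Hence, for any $f=f_0+f_1\in L^2(\mu)$,
\[
\ip{\Pi f}{\bar A\phi}=\ip{f_1}{\bar A\phi}+\ip{f_0-\Pi f_0}{A^*w}-\ip{Af_0}w.
\]
By Lemma~\ref{lem:form} and~\eqref{eq:micro}, each of $\|f_1\|$, $\|f_0-\Pi f_0\|$ and $\|Af_0\|$ is at most $C\cQ(f)^{1/2}$. Thus
\[
\|f-\Pi f\|^2\leq C\cQ(f),\qquad\ip{\Pi f}{\bar A\phi}\leq C\cQ(f)^{1/2}|\phi|_*.
\]
As $C_c^\infty$ is a core for $\bar A$, we may take $\phi=u:=(I+\bar A)^{-1}\Pi f$. Then $\ip{\Pi f}{\bar Au}=|u|_*^2=\|\Pi f-u\|^2+\cE(u)$. Therefore $\|f-u\|^2+\cE(u)\leq C\cQ(f)$. The map $f\mapsto u$ is Markovian, so $\cE\preceq\cQ$.

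\smallskip\noindent\underline{Reversible samplers}. For the overdamped diffusion, $\cQ\leq\cE$. Moreover, $u:=(I+\bar A)^{-1}f$ satisfies $\|f-u\|^2+\cE(u)=\ip f{\bar A(I+\bar A)^{-1}f}\leq\cQ(f)$.

For a kernel $\mathsf K$, the spectral theorem gives $\cQ(f)\asymp\iint(f(y)-f(x))^2\mathsf K(x,\ud y)\pi(\ud x)$. Let $u$ be the convolution of $f$ with a smooth probability density supported in $\{|x|\leq\delta\}$. Then
\[
|u(x)-f(x)|^2+|\nabla u(x)|^2\leq C\int_{|y-x|\leq\delta}(f(y)-f(x))^2\ud y,
\]
which proves $\cE\preceq\cQ$. If $f\in H^1(\pi)$, the $\pi$-integral of the right-hand side is at most $C\cE(f)$, since $U$ is Lipschitz. Also $|\nabla u(x)|^2\leq C\int_{|\xi-x|\leq\delta}|\nabla f(\xi)|^2\ud\xi$. With $a:=1+\|\nabla U\|_\infty$, it follows that
\[
(u(y)-u(x))^2\leq C|y-x|^2e^{a|y-x|}\int e^{-a|\xi-x|}|\nabla f(\xi)|^2\ud\xi.
\]
Integrating against $\mathsf K(x,\ud y)\pi(\ud x)$ gives $\cQ(u)\leq C\cE(f)$. Hence $\cQ\preceq\cE$.
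\end{proof}

The algorithms listed after A$_{\mathrm R}$ do satisfy it. Each proposes $x+hp+b(x,p)$, where $h>0$, $p$ is standard Gaussian, and $b$ is bounded and uniformly Lipschitz in $p$. This gives the exponential moments. By Brouwer's theorem, the image of a fixed ball of values of $p$ covers the unit ball about $x$. On this ball of values of $p$ the acceptance probability is bounded below. A Lipschitz map expands volume by a bounded factor, so the minorisation follows.

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Proposition~\ref{prop:forms} and Lemma~\ref{lem:compare} give $\beta_\pi(Cs)\leq2\beta(s)$ and $r_\pi(Ct)\leq Cr(t)$. In particular $\beta>0$. Under the additional assumption they also give the reverse comparisons. Theorems~\ref{thm:rate} and~\ref{thm:clt} now imply all claims except the last sentence of (c).

For the two diffusions, $\partial_t+A$ is hypoelliptic. Fix $z$, and let $D$ be a ball centred at the origin with $z$ in its interior. By the closed graph theorem, continuous solutions of $(\partial_u+A)F=0$ satisfy
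\[
|F(t,z)|\leq C\int_{t-1}^{t+1}\int_D|F(u,\cdot)|\,\ud\mu\,\ud u,
\]
with $C$ independent of $t$. Apply this to $F(u,\cdot)=P_ug-\nu P_tg$, where $\nu=\mu(\,\cdot\mid D)$ and $g$ is continuous with $|g|\leq1$. By~\eqref{eq:shift} and~\eqref{eq:points}, $\|\delta_zP_t-\nu P_t\|_{\TV}\leq C\beta(t)/t$ for $t\geq2$. Hence $d_z\asymp\beta\asymp\beta_\pi$.
\end{proof}

\begin{proof}[Proof of the claims in Example~\ref{ex:profiles}]
The argument is standard, cf.~\cite{CGGR}. Set $p=0$ in the polynomial case. Integration along rays shows that $\bar\pi(\ell+\ell^{1-p})\geq c\bar\pi(\ell)$. It also shows that $\bar\pi$ is regularly varying with index $-\alpha$ if $p=0$, and that $-\log\bar\pi(\ell)\asymp\ell^p$ if $p>0$.

Let $\Phi$ be a smooth vector field equal to $x|x|^{p-2}$ for large $|x|$. Outside a ball, $\Phi\cdot\nabla U-\operatorname{div}\Phi\geq c|\Phi|^2$. Moreover,
\[
\int(\Phi\cdot\nabla U-\operatorname{div}\Phi)h^2\ud\pi=2\int h\,\Phi\cdot\nabla h\,\ud\pi.
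\]
Cauchy--Schwarz and the Poincar\'e inequality on the ball give $\int(1+|x|)^{2p-2}h^2\ud\pi\leq C\cE(h)$ whenever $h$ has mean zero on the ball. Hence $\beta_\pi(C\ell^{2-2p})\leq\bar\pi(\ell)$ for $\ell\geq1$. A radial function rising from $0$ to $1$ on $[\ell,\ell+\ell^{1-p}]$ gives $\beta_\pi(c\ell^{2-2p})\geq c\bar\pi(\ell)$. The first two claims follow, since $\inf_\ell(\ell^p+t\ell^{2p-2})\asymp t^{p/(2-p)}$ for $p\in(0,1)$.

For a product measure, the Efron--Stein inequality gives $\max_i\beta_{\pi_i}\leq\beta_\pi\leq\sum_i\beta_{\pi_i}$. Linear maps and bounded changes of $U$ alter $\beta_\pi$ and its argument only by constant factors. This proves the third claim.
\end{proof}

\subsection{The Zig-Zag process without refreshment}
Under A$_{\mathrm Z}$ we have $|\partial_iU(x)|\asymp|(\Sigma x)_i|/(1+|x|^2)$. The dissipation thus degenerates both at infinity and on $n$ hyperplanes. The first degeneracy will be handled by scaling, and the second by the following lemma.

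\begin{lem}\label{lem:local}
Let $D$ be the ball $\{|x|\leq4\}$ or a connected component of $\{1\leq|x|\leq4\}$, and let $D'$ be its open $\frac12$-neighbourhood. Put $\Omega:=[0,1]\times D\times\{\pm1\}^n$ and $\Omega':=(-1,2)\times D'\times\{\pm1\}^n$. Then every $g\in L^2(\Omega')$ satisfies
\[
\inf_{a\in\R}\int_\Omega|g-a|^2\leq CJ(g),\qquad J(g):=\int_{\Omega'}\Big(|\partial_tg-v\cdot\nabla_xg|^2+\sum_i|(\Sigma x)_i|\,|F_ig-g|^2\Big).
\]
\end{lem}

\begin{proof}
Call a set $O\subset\Omega'$ \emph{controlled} if $\inf_a\int_O|g-a|^2\leq C_OJ(g)$ for all $g$. The union of two controlled sets that overlap in positive measure is controlled.

We use two kinds of measure-preserving \emph{moves}. The first is $(t,x,v)\mapsto(t-u,x+uv,v)$, for $u$ of either sign, along a segment in $\Omega'$. The second is the flip of $v_i$ at a point where $(\Sigma x)_i\neq0$. If a finite composition $\Theta$ of moves is allowed at a point, then $\int_O|g\circ\Theta-g|^2\leq CJ(g)$ for a small neighbourhood $O$ of that point. So $O$ is controlled whenever $\Theta O$ is.

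Call a point \emph{regular} if $(\Sigma x)_i\neq0$ for all $i$. Near a regular point all flips are allowed, and the vectors $(-1,v')$, $v'\in\{\pm1\}^n$, span $\R^{1+n}$. So every small translation $y$ of $(t,x)$ is a composition of a bounded number of moves, and $\int_O|g(\cdot+y)-g|^2\leq CJ(g)$ uniformly in $y$. Integrating over $y$ shows that a regular point has a controlled neighbourhood.

A regular point can be reached from every point of $\Omega'$. To see this, choose a reachable point $(t,x,v)$ for which $\mathcal I:=\{i:(\Sigma x)_i\neq0\}$ has maximal size. We may flip to any $v'$ that agrees with $v$ outside $\mathcal I$, and then move a short distance. By maximality, $(\Sigma v')_j=0$ for all $j\notin\mathcal I$. The average $\bar v$ of these vectors $v'$ vanishes on $\mathcal I$ and equals $v$ elsewhere. Thus $\bar v^\intercal\Sigma\bar v=0$, which forces $\bar v=0$ and $\mathcal I=\{1,\dots,n\}$.

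Every point therefore has a controlled neighbourhood. By compactness and connectedness, $[0,1]\times D\times\{v\}$ is controlled for each $v$. Flips near a regular point link the different velocities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zigzag}]
The function $\bar\pi$ is regularly varying with index $-\alpha$. The process moves at speed $\sqrt n$, so $d_\nu(t)\geq\bar\pi(C+\sqrt n\,t)\geq c\bar\pi(t)$ for $t\geq1$. Condition (i) holds by Section~\ref{subsec:flip_proof}, and hence so does~\eqref{eq:dupper}. It thus suffices to prove $N\leq C\bar\pi$.

Let $0\leq f\leq1$, $f_t:=P_tf$ and $\Gamma f:=\sum_i|\partial_iU|(F_if-f)^2$. The generator is a bounded perturbation of $v\cdot\nabla_x$, and integration by parts gives $\ip{Ah}h=\frac14\mu(\Gamma h)$ on $\cD(A)$. Consequently,
\begin{equation}\label{eq:zzenergy}
\Var_\mu(f)-\Var_\mu(f_t)=\frac12\int_0^t\mu(\Gamma f_u)\ud u,\qquad|\partial_tf_t-v\cdot\nabla_xf_t|^2\leq\frac{C\,\Gamma f_t}{1+|x|}.
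\end{equation}

Let $D_0:=\{|x|\leq4\}$ and $D_k:=\{2^k\leq|x|\leq2^{k+2}\}$ for $k\geq1$. If $n=1$, the two half-lines are treated separately in what follows. Let $D_k'$ be the $2^{k-1}$-neighbourhood of $D_k$. These sets have bounded overlap, and the oscillation of $U$ on them is uniformly bounded. Let $m_k(f)$ be the $\mu$-average of $f$ over $\{x\in D_k\}$, and put $V_k(f):=\int_{\{x\in D_k\}}(f-m_k(f))^2\ud\mu$.

Let $\ell=2^k$ and $t_0\geq\ell$. Apply Lemma~\ref{lem:local} to $g(t,x,v):=f_{t_0+\ell t}(\ell x,v)$. Both terms in the integrand of $J(g)$ are bounded by $C\ell\,(\Gamma f_{t_0+\ell t})(\ell x,v)$. Hence
\[
\int_{t_0}^{t_0+\ell}V_k(f_t)\ud t\leq C\ell\int_{t_0-\ell}^{t_0+2\ell}\int_{\{x\in D_k'\}}\Gamma f_t\,\ud\mu\,\ud t.
\]
Let $s=2^j$. Sum over $t_0=s,s+\ell,\dots,2s-\ell$ and over $k\leq j$. By~\eqref{eq:zzenergy},
\begin{equation}\label{eq:zzsum}
\frac1s\int_s^{2s}\sum_{k\leq j}V_k(f_t)\ud t\leq C\big(\Var_\mu(f)-\Var_\mu(f_{3s})\big).
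\end{equation}

Put $p_k:=\pi(D_k)$. The overlap of $D_{k-1}$ and $D_k$ has mass comparable to $p_k$, so $p_k(m_k-m_{k-1})^2\leq C(V_k+V_{k-1})$. By regular variation, $p_k/p_i\leq C2^{-\alpha(k-i)/2}$ for $i\leq k$. Therefore
\[
p_k^{1/2}|m_k-m_0|\leq C\sum_{i\leq k}2^{-\alpha(k-i)/4}V_i^{1/2}.
\]
Young's convolution inequality gives $\Var_\mu(f)\leq\int(f-m_0(f))^2\ud\mu\leq C\sum_{k\leq j}V_k(f)+\bar\pi(s)$. Apply this to $f_t$, average over $t\in[s,2s]$ and use~\eqref{eq:zzsum}. Since the variance decreases in time,
\[
\Var_\mu(f_{3s})\leq C\big(\Var_\mu(f)-\Var_\mu(f_{3s})\big)+\bar\pi(s).
\]
Replacing $f$ by $f_t$, we obtain $N(t+3s)\leq\vartheta N(t)+\bar\pi(s)$, with $\vartheta<1$ independent of $t$ and $s$. Iterate this $L$ times, with a dyadic $s\in(t/(6L),t/(3L)]$. The result is $N(2t)\leq\vartheta^LN(t)+C_L\bar\pi(t)$ for large $t$. For a large fixed $L$, this is~\eqref{eq:iterate} with $b=\bar\pi$.
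\end{proof}

\section{Conclusion}\label{sec:conclusion}

Under the flip condition, the subexponential rate of a Markov process is determined by its mean square displacement over unit time. Several questions are not settled by our arguments.

\paragraph{\textbf{Sharper asymptotics.}}
If $\beta$ is not doubling, Theorem~\ref{thm:rate} loses a power $\eps$ and a constant in time, and covers only initial laws with a density. Can Theorem~\ref{thm:split} be used to find the constant in the stretched exponential rate of (KL), or the rate in $f$-variation?

\paragraph{\textbf{Samplers without refreshment.}}
Theorem~\ref{thm:zigzag} treats elliptical targets. For a general target, the rate of the unrefreshed Zig-Zag process should depend on the position of its ridges relative to the coordinate axes. We do not know a variational formula in this case.

\paragraph{\textbf{Degenerate damping and non-equilibrium systems.}}
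Condition (ii) fails if only some momenta are damped, and (i) fails for heat baths at different temperatures, as in~\cite{H}. For such systems the drift conditions of~\cite{H,BM} remain the natural tool.

\end{document}
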